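\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Lk}{Lk}

\begin{document}

\title[Dimension, Ground Rings and Direct Products]{Cohomological Dimension, Ground Rings and Direct Products of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $d\geq 1$ we construct a group with a finite classifying space whose cohomological dimension is $d$ over $\BQ$ and $2d-1$ over $\BZ$. For $d=3$ the group can be taken hyperbolic. This answers the question of M.~Davis whether the ratio of the two dimensions can be less than $2/3$. We also construct a duality group of dimension $3$ whose dualizing module is not free abelian. Both constructions give new ways in which the product formula for dimension, true over every field, fails over $\BZ$.
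\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

A group $G$ has {\it type $F$} if there is a finite $K(G,1)$-complex. Such a group is torsion-free. Its {\it cohomological dimension} $\cd_RG$ over a non-zero commutative ring $R$ is the largest $n$ for which $H^n(G;RG)\neq 0$. These cohomology groups are the compactly supported cohomology groups of the universal cover, so they record the behavior of $G$ at infinity. We write $\cd G$ when $R=\BZ$, and $\vcd_R$ for the dimension of a torsion-free subgroup of finite index.

In \cite{BG} Bieri and Geoghegan showed that another invariant at infinity, the sequence of $\Sigma$-invariants, obeys a direct product formula over every field. Over $\BZ$ their formula is false \cite{Schutz}, because a tensor product of non-zero homology classes can vanish. They recovered it for groups whose integral and rational invariants agree. Dimension follows the same pattern. The {\bf Product Formula}
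$$\cd_R(G\times H)=\cd_RG+\cd_RH$$
holds for groups of type $F$ when $R$ is a field, and over $\BZ$ it must be replaced by
\begin{equation}\label{max}
\cd (G\times H)=\max_k\,(\cd_kG+\cd_kH),
\end{equation}
where $k$ runs over the prime fields; see Proposition \ref{fields} and \cite{Dran2}. In both settings one is left with the question of how differently a single group can look over different ground rings. We study that question for dimension and for $H^*(G;RG)$.

Bestvina and Mess \cite{BM} found torsion-free hyperbolic groups with $\cd_\BQ G=2$ and $\cd G=3$. Further examples among subgroups of Coxeter groups are due to Dicks and Leary \cite{DL} and to Dranishnikov \cite{Dran}, who obtained two groups of dimension $3$ whose product has dimension $5$. Direct powers make the difference $\cd G-\cd_\BQ G$ as large as one likes, but they leave the ratio $\cd_\BQ G/\cd G$ at $2/3$. To our knowledge no smaller ratio was known for any group of type $F$. A question of Davis, recorded in \cite{Kap}, asks for a torsion-free hyperbolic group with a smaller ratio.

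Our first two results pass this bound.

\begin{theorem}\label{Thm1}
Let $p$ be a prime and let $d\geq 1$. There is a group $G$ of type $F$, of finite index in a right-angled Coxeter group, such that
$$\cd G=\cd_{\BF_p}G=2d-1,$$
while $\cd_kG=d$ for every field $k$ whose characteristic is not $p$.
\end{theorem}

\begin{theorem}\label{Thm2}
There is a torsion-free hyperbolic group $G$ with $\cd_\BQ G=3$ and $\cd G=5$.
\end{theorem}

By \cite{BM}, the boundary of the latter group has covering dimension $4$ and rational cohomological dimension $2$. For products we obtain:

\begin{cor}\label{Cor}
For every $d\geq1$ there are groups $G$ and $H$ of type $F$ with $\cd G+\cd H=4d-2$ and $\cd(G\times H)=3d-1$.
\end{cor}

\begin{proof}
Apply Theorem \ref{Thm1} to two different primes and use \eqref{max}.
\end{proof}

These examples are caused by torsion in $H^*(G;\BZ G)$. A tensor product can also vanish because of divisibility, as in $\BZ[1/p]\otimes\BF_p=0$. This never arises for Coxeter groups, where $H^*(G;\BZ G)$ is a direct sum of finitely generated abelian groups \cite{Davis}, and whether it can arise at all is an old question. A group of type $F$ is a {\it duality group} of dimension $n$, in the sense of Bieri and Eckmann \cite{BE}, if $H^j(G;\BZ G)$ vanishes for $j\neq n$ and the {\it dualizing module} $H^n(G;\BZ G)$ is torsion-free. The question for such groups is whether this module must be free abelian; compare \cite[VIII.10]{Brown}. It need not be.

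\begin{theorem}\label{Thm3}
Let $p$ be a prime.
\begin{enumerate}
\item There is a duality group of type $F$ and of dimension $3$ whose dualizing module, as an abelian group, has $\BZ[1/p]$ as a direct summand.
\item There is a group $G$ of type $F$ with $\cd_{\BF_p}G=2$ and $\cd_\BQ G=\cd G=3$.
\end{enumerate}
\end{theorem}

By the criterion of Geoghegan and Mihalik \cite{GM}, the $2$-dimensional homology at infinity of the group in (1) is not semistable. The group in (2) and the group of Theorem \ref{Thm1} with $d=2$ violate the Product Formula over $\BZ$, although they are built from the same prime.

We do not decide whether $\cd_\BQ G/\cd G$ can be $1/2$ or less. Nor do we settle the corresponding freeness question for $H^2(G;\BZ G)$.

Several of our tools come from earlier work. Using a thickened quotient of one Davis complex as the nerve of a new Coxeter group is an idea of Osajda \cite{Osajda}. Its effect on dimension was studied by Constantinescu, Kahle and Varbaro \cite{CKV}. That step raises the dimension by one. Our addition is a surgery, in the spirit of Pontryagin's surfaces, after which the dimension goes up at the prime $p$ but not over $\BQ$. Theorem \ref{Thm2} also uses results of Davis and Okun \cite{DO} and of Fisher \cite{Fisher}. For Theorem \ref{Thm3} we apply Davis' reflection group trick \cite[Chapter~11]{Davisbook}, and his method of computation \cite{Davis}, to a chamber which is not a manifold.

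\section{Dimension over a field}\label{Basic}

Let $\Lambda$ be a subring of $\BQ$. By a {\it $\Lambda$-field} we mean a prime field which is a $\Lambda$-algebra. The following is well known.

\begin{prop}\label{fields}
Let $G$ and $H$ have type $F$. Then $\cd_\Lambda G$ is the maximum of $\cd_kG$ over all $\Lambda$-fields $k$, and $\cd_k(G\times H)=\cd_kG+\cd_kH$ for every field $k$.
\end{prop}

\begin{proof}
Put $n=\cd_\Lambda G$ and $C=H^n(G;\Lambda G)$. Then $C$ is a non-zero finitely generated $\Lambda G$-module, and $H^n(G;M)=C\otimes_{\Lambda G}M$ for all $\Lambda G$-modules $M$ \cite[VIII.6]{Brown}. So $\cd_kG\leq n$, with equality exactly when $C\otimes_\Lambda k\neq0$. A simple quotient of $C$ is a vector space over some $\Lambda$-field, and equality holds for that field. The second assertion follows from the K\"unneth formula.
\end{proof}

Let $L$ be a flag complex and $A$ a set of vertices. We write $L[A]$ for the full subcomplex on those vertices of $L$ which belong to $A$, and $L-A$ for the full subcomplex on the others. Links of simplices are full subcomplexes. For $d\geq 1$ we call $L$ {\it $d$-Leray over $k$} if $H_j(L[A];k)=0$ for all $A$ and all $j\geq d$.

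The right-angled Coxeter group $W_L$ has one generator of order $2$ for each vertex of $L$, subject to the relations that adjacent generators commute. When $L$ is finite, $W_L$ is residually finite and its torsion-free subgroups of finite index have type $F$. We need two further facts.

\begin{theorem}\label{Cox}
Let $L$ be a finite flag complex, $k$ a field and $d\geq 1$.
\begin{enumerate}
\item $\vcd_kW_L\leq d$ if and only if $L$ is $d$-Leray over $k$.
\item $W_L$ is hyperbolic if and only if no full subcomplex of $L$ is a $4$-cycle.
\end{enumerate}
\end{theorem}

Part (1) follows from Davis' computation \cite{Davis}, applied to $W_L$ and to its subgroups $W_{L[A]}$; see also \cite{CKV}. Part (2) is due to Gromov and Moussong \cite[Chapter~12]{Davisbook}.

\begin{lemma}\label{local}
Let $X$ be a finite flag complex whose vertex links are $d$-Leray over $k$. Then $X$ is $(d+1)$-Leray, and $H_j(X[A];k)\to H_j(X;k)$ is injective for all $A$ and all $j\geq d$. In particular, $X$ is $d$-Leray if $H_d(X;k)=0$.
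\end{lemma}

\begin{proof}
Add vertices one at a time. If $v\notin A$ and $F=\Lk(v)[A]$, there is an exact sequence
$$\tilde H_j(F)\to \tilde H_j(X[A])\to \tilde H_j(X[A\cup v])\to \tilde H_{j-1}(F).$$
The first term vanishes for $j\geq d$, and the last for $j\geq d+1$.
\end{proof}

\section{The thickened Davis complex}\label{Thick}

In this section $L$ is a finite flag complex and $W=W_L$. The Davis complex $\Sigma$ is a CAT(0) cube complex with vertex set $W$. Its cubes correspond to the cosets $wW_\tau$, where $\tau$ is a simplex of $L$ or is empty, and every vertex link is $L$. The {\it thickening} $T$ is the simplicial complex with vertex set $W$ whose simplices are the sets contained in a cube. Distances are measured in the $1$-skeleton of $T$, and $B(x,r)$ is the set of vertices at distance at most $r$ from $x$.

We use the following standard properties \cite{BV,Helly}.
\begin{itemize}
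\item[(T1)] $T$ is flag. The distance between two vertices is the largest number of pairwise disjoint hyperplanes of $\Sigma$ separating them.
\item[(T2)] Each ball $B(x,r)$ is {\it convex}, i.e., it is the vertex set of a convex subcomplex of $\Sigma$. Finitely many pairwise intersecting convex sets have a non-empty convex intersection.
\end{itemize}
The complex $T$ is the nerve of the cover of $\Sigma$ by the open stars of its vertices. A non-empty intersection of these is the open star of a cube, and so is contractible. By the nerve theorem $T$ is contractible. For the same reason $T[C]$ is contractible for each non-empty convex set $C$.

\begin{lemma}\label{links}
Every vertex link of $T$ contains $L$ as a full subcomplex. If $L$ is $d$-Leray over $k$, then so is every vertex link of $T$.
\end{lemma}

\begin{proof}
The vertices of $\Lk_T(1)$ correspond to the non-empty simplices of $L$, and a set of them spans a simplex exactly when their union is a simplex of $L$. The $0$-simplices therefore span a full copy of $L$.

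A full subcomplex of $\Lk_T(1)$ is the nerve of a family of open stars of simplices of $L$. Hence it is homotopy equivalent to their union $O\subseteq |L|$. If $O\neq|L|$, let $\sigma$ be maximal among the simplices whose interior is not in $O$, and let $O'$ be the union of $O$ and the interior of $\sigma$. Then $O'$ is again a union of open stars. By excision,
$$H_{j+1}(O',O;k)\cong\tilde H_j(\Lk_L\sigma;k),$$
which vanishes for $j\geq d$. Repeating this step, we embed $H_j(O;k)$ in $H_j(L;k)=0$.
\end{proof}

\begin{lemma}\label{ball}
Let $B=B(x,r)$ and $S=B(x,r+1)\setminus B$. Let $\sigma$ be a simplex of $T[S]$ and let $A\subseteq S$. Then $\Lk_T(\sigma)[A\cup B]$ is contractible.
\end{lemma}

\begin{proof}
We argue by induction on $|A|$, for all $\sigma$ at once. The sets $B$ and $B(v,1)$, $v\in\sigma$, meet pairwise. By (T2) their intersection is non-empty and convex, which settles the case $A=\emptyset$. Now let $a\in A$. If $a$ is a vertex of the complex in question, its link there is $\Lk_T(\sigma\cup a)[(A\setminus a)\cup B]$. This is contractible by induction, so deleting $a$ does not change the homotopy type.
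\end{proof}

The next lemma is a form of the convexity properties used in \cite{Osajda}.

\begin{lemma}\label{square}
Assume that $W$ is hyperbolic. Then $T$ has no full $4$-cycle. Moreover, if $r\geq1$ and $u\notin B(x,r)$, the neighbors of $u$ in $B(x,r)$ are pairwise adjacent.
\end{lemma}

\begin{proof}
Reflections in crossing hyperplanes commute, and reflections in disjoint hyperplanes generate an infinite dihedral group. So two disjoint hyperplanes cannot both cross two other disjoint hyperplanes, since $W$ contains no $\BZ^2$. Note also that two hyperplanes separating the same pair of adjacent vertices must cross.

Suppose $a,b,a',b'$ is a full $4$-cycle. Choose disjoint hyperplanes $g,g'$ separating $a$ from $a'$, and disjoint hyperplanes $h,h'$ separating $b$ from $b'$. By (T1), $b$ and $b'$ lie between $g$ and $g'$, while $a$ and $a'$ lie between $h$ and $h'$. Thus each of the four pairs in $\{g,g'\}\times\{h,h'\}$ separates the ends of one edge of the cycle. All four pairs cross, which is impossible.

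For the second statement let $a,b\in B(x,r)$ be neighbors of $u$. Let $h_1,\dots,h_{r+1}$ be disjoint hyperplanes separating $x$ from $u$, listed starting from $x$. Then $a$ and $b$ lie between $h_r$ and $h_{r+1}$. Let $g$ be a hyperplane separating $a$ from $b$. It separates $u$ from one of them, so it crosses $h_{r+1}$. If it did not cross $h_r$, then $h_1,\dots,h_r,g$ would be disjoint hyperplanes separating $x$ from one of $a,b$, contrary to (T1). So every such $g$ crosses both $h_r$ and $h_{r+1}$. No two of them can be disjoint, and hence $a$ and $b$ are at distance at most $1$.
\end{proof}

Call a subgroup $\Gamma$ of finite index in $W$ {\it $\rho$-deep} if its elements have even length and its non-trivial elements move every vertex of $T$ a distance at least $\rho$. By residual finiteness such subgroups exist for every $\rho$. If $\rho\geq 5$, then $T/\Gamma$ is a finite flag $K(\Gamma,1)$-complex with the same vertex links as $T$, and its full $4$-cycles lift to full $4$-cycles of $T$.

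\begin{lemma}\label{class}
Let $\Gamma$ be $5$-deep and $X=T/\Gamma$. If $\tilde H_{n-1}(L;\BF_p)\neq0$, there is a class in $H_n(X;\BF_p)$ whose image in $H_n(X,X-v;\BF_p)$ is non-zero for every vertex $v$.
\end{lemma}

\begin{proof}
The chamber of $\Sigma$ centered at $1$ is the cone on the barycentric subdivision of $L$. Let $c$ be the cone on a cycle representing a non-zero class $z\in\tilde H_{n-1}(L;\BF_p)$. Every simplex in the base of the chamber is fixed by a generator of $W$. Hence $\sum_w(-1)^{\ell(w)}wc$, where $\ell$ is word length, is a locally finite cycle. It is $\Gamma$-invariant, so it defines a cycle in $\Sigma/\Gamma$ whose local homology class at each vertex is $\pm z$. The open stars of the vertices other than $v$ cover the complement of the point $v$. So the nerve theorem identifies the map to local homology at $v$ with $H_n(X)\to H_n(X,X-v)$.
\end{proof}

Finally, homology in the top dimension can be detected on balls of bounded radius.

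\begin{lemma}\label{detect}
Assume $\vcd_\Lambda W\leq d$. There is an integer $r\geq 1$ with the following property. Let $\Gamma$ be $5$-deep, let $X=T/\Gamma$, let $k$ be a $\Lambda$-field, and let $0\neq\xi\in H_d(X;k)$. Then there is $w\in W$ such that $\xi$ is not in the image of $H_d(X-\bar B;k)$, where $\bar B$ is the image of $B(w,r)$ in $X$.
\end{lemma}

\begin{proof}
For any such $\Gamma$ we have $H^d_c(T;\Lambda)=H^d(\Gamma;\Lambda\Gamma)$. Since $\cd_\Lambda\Gamma\leq d$, this is a finitely generated $\Lambda W$-module. Choose finitely many compactly supported cocycles $f_i$ which generate it, and choose $r$ so that they are supported in $T[B(1,r)]$. This choice does not involve $\Gamma$ or $k$.

The functor $H^d(\Gamma;-)$ is right exact on $\Lambda\Gamma$-modules and commutes with direct sums. So $H^d(X;k)$ is spanned by the cocycles obtained by summing the $wf_i$ over $\Gamma$. One of these is non-zero on $\xi$, and it vanishes on the corresponding complex $X-\bar B$.
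\end{proof}

\section{Raising the dimension at one prime}\label{Surgery}

Given an epimorphism $\chi:\Gamma\to\BZ$, we write $\Gamma_m=\chi^{-1}(m\BZ)$. We say that $W$ has {\it Property $(P_d)$ over $\Lambda$} if $\vcd_\Lambda W\leq d$ and the following holds:

\medskip
{\it Every subgroup of finite index in $W$ contains a subgroup $\Gamma$ of finite index, with an epimorphism $\chi:\Gamma\to\BZ$, such that $\Gamma$ acts trivially by conjugation on $H_d(\Gamma_m;k)$ for all $m\geq 1$ and all $\Lambda$-fields $k$.}
\medskip

Theorems \ref{Thm1} and \ref{Thm2} both rest on the next proposition.

\begin{prop}\label{step}
Let $p$ be a prime which is invertible in $\Lambda$, and let $d\geq 2$. Let $L$ be a finite flag complex such that $W=W_L$ has Property $(P_d)$ over $\Lambda$ and $\tilde H_{n-1}(L;\BF_p)\neq 0$. Then there is a finite flag complex $L'$ such that:
\begin{enumerate}
\item $L$ is a full subcomplex of $L'$;
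\item $\vcd_\Lambda W_{L'}\leq d$ and $\vcd W_{L'}\leq\vcd W+1$;
\item $H_n(L';\BF_p)\neq0$;
\item $W_{L'}$ is hyperbolic if $W$ is.
\end{enumerate}
\end{prop}

\begin{proof}
Take $r$ from Lemma \ref{detect} and put $\rho=2r+10$. Choose a $\rho$-deep subgroup $\Gamma$, and an epimorphism $\chi$, as in Property $(P_d)$.

\smallskip
{\it Claim 1:} For some $m$ there is a $\Gamma_m$-invariant set $P\subseteq W$ which meets every $\Gamma$-orbit and whose points are at mutual distance at least $\rho$.

{\it Proof:} Let $w_1,\dots,w_s$ represent the $\Gamma$-orbits, and define $h:W\to\BZ$ by $h(\gamma w_i)=\chi(\gamma)$. By cocompactness there is an integer $c\geq1$ such that $|h(u)-h(v)|<c$ whenever $u$ and $v$ are at distance less than $\rho$. Choose $\gamma_i\in\Gamma$ with $\chi(\gamma_i)=ic$. Put $m=sc$ and $P=\bigcup_i\Gamma_m\gamma_iw_i$. Points of $P$ in different $\Gamma$-orbits have values of $h$ differing by at least $c$. Distinct points in the same orbit are at distance at least $\rho$ because $\Gamma$ is $\rho$-deep. This proves the Claim.

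\smallskip
Define full subcomplexes of $T$ by
$$Y=T-\bigcup_{x\in P}B(x,r),\qquad N=T\Big[\bigcup_{x\in P}B(x,r+1)\Big],\qquad Z=Y\cap N.$$
Then $T=Y\cup N$, and the components of $N$ are contractible. Put $\bar X=T/\Gamma_m$ and $\tilde X=T/\Gamma_{pm}$, and use bars and tildes in the same way for the quotients of $Y$, $N$ and $Z$. The covering $\tilde X\to\bar X$ has deck group $C=\Gamma_m/\Gamma_{pm}$, of order $p$.

{\it We define $L'$ to be the quotient of $\tilde Y$ obtained by identifying the points of each $C$-orbit in $\tilde Z$.} Thus we remove some balls from $\tilde X$ and glue their frontiers together, $p$ at a time. The group $C$ acts on $L'$. It fixes the subcomplex $\bar Z$ pointwise and acts freely elsewhere, and $L'/C=\bar Y$.

Here is a local description. For $x\in P$ let
$$Z_x=T[B(x,r+1)\setminus B(x,r)],\qquad D_x=T[B(x,r+4)\setminus B(x,r)].$$
By the choice of $\rho$, different complexes $D_x$ are disjoint and no edge joins them. So $L'$ is a simplicial complex which, near the image of $Z_x$, consists of $p$ copies of $D_x$ glued along $Z_x$. We call these copies {\it sheets}. Each sheet is a full subcomplex of $L'$. Two vertices outside $Z_x$ in different sheets are not adjacent.

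A set of pairwise adjacent vertices of $L'$ either misses $\bar Z$, and so lies in $\tilde X$, or else lies in one sheet. Hence $L'$ is flag. The link of a vertex outside $\bar Z$ is a vertex link of $T$, so (1) follows from Lemma \ref{links}.

\smallskip
{\it Claim 2:} Let $k$ be any field and $e\geq1$. If $L$ is $e$-Leray over $k$, so is every vertex link of $L'$.

{\it Proof:} By Lemma \ref{links} we need only consider a vertex $v$ of some $Z_x$. Write $M=\Lk_T(v)$ and $B=B(x,r)$. A full subcomplex $F$ of $\Lk_{L'}(v)$ consists of complexes $F_i=M[A_0\cup A_i]$, one in each sheet, glued along $F_0=M[A_0]$. Here $A_0$ lies in $Z_x$, and $A_1,\dots,A_p$ lie outside $B(x,r+1)$. No vertex of $A_i$ is adjacent to a vertex of $B$ when $i\geq 1$. Therefore
$$H_j(F_i,F_0)\cong H_j\big(M[A_0\cup A_i\cup B],\,M[A_0\cup B]\big)\cong \tilde H_j\big(M[A_0\cup A_i\cup B]\big),$$
where the second isomorphism comes from Lemma \ref{ball}. By Lemma \ref{links} this group vanishes for $j\geq e$, and so does $H_j(F_0)$. Since $H_j(F,F_0)=\bigoplus_iH_j(F_i,F_0)$, we get $H_j(F)=0$ for $j\geq e$.

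\smallskip
{\it Claim 3:} $H_d(\bar Y;k)=0$ for every $\Lambda$-field $k$.

{\it Proof:} By Theorem \ref{Cox} and Lemma \ref{links}, the vertex links of $\bar X$ are $d$-Leray over $k$. By Lemma \ref{local}, $H_d(\bar Y;k)$ embeds in $H_d(\bar X;k)=H_d(\Gamma_m;k)$. Suppose $\xi\neq0$ lies in the image, and let $w$ be given by Lemma \ref{detect}. Choose $\gamma\in\Gamma$ with $\gamma w\in P$. Since $\gamma\xi=\xi$, the class $\xi$ is not carried by the complement in $\bar X$ of the image of $B(\gamma w,r)$. But that complement contains $\bar Y$, a contradiction.

\smallskip
{\it Claim 4:} $H_d(L';k)=0$ for every $\Lambda$-field $k$.

{\it Proof:} Let $\varepsilon=\frac1p\sum_{g\in C}g\in kC$. The chain complex $\varepsilon C_*(L';k)$ is isomorphic to $C_*(\bar Y;k)$, so its homology in degree $d$ vanishes by Claim 3. Since $C$ fixes $\bar Z$ pointwise, the complementary summand is
\begin{align*}
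(1-\varepsilon)C_*(L';k)&\cong(1-\varepsilon)C_*(L',\bar Z;k)\\
&\cong(1-\varepsilon)C_*(\tilde Y,\tilde Z;k)\cong(1-\varepsilon)C_*(\tilde X,\tilde N;k).
\end{align*}
The components of $\tilde N$ are contractible and $d\geq 2$, so $H_d(\tilde X,\tilde N;k)=H_d(\Gamma_{pm};k)$. By Property $(P_d)$ this group is annihilated by $1-\varepsilon$. The Claim follows.

\smallskip
By Claims 2 and 4 and Lemma \ref{local}, $L'$ is $d$-Leray over every $\Lambda$-field. By Claim 2 with $e=\vcd W$, it is $(\vcd W+1)$-Leray over every field. Now (2) follows from Theorem \ref{Cox} and Proposition \ref{fields}.

To prove (3), let $\omega$ be a simplicial $n$-cycle of $\bar X$ over $\BF_p$ representing the class in Lemma \ref{class}. Let $\omega_0$ be the part of $\omega$ supported on simplices which are not in $\bar N$. Then $\omega_0$ is a chain of $\bar Y$, and $\partial\omega_0$ lies in $\bar Z$. Take the sum of all lifts to $\tilde Y$ of the terms of $\omega_0$, and let $\omega'$ be its image in $L'$. The $p$ lifts of a simplex of $\bar Z$ have been identified, so
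$$\partial\omega'=p\,\partial\omega_0=0.$$
At a vertex $v$ outside $\bar Z$, the cycle $\omega'$ has the same local homology class as $\omega$ has at the image of $v$. That class is not zero. Hence $\omega'$ does not bound.

Finally, let $W$ be hyperbolic and suppose that $L'$ has a full $4$-cycle. By Lemma \ref{square} the cycle can neither miss $\bar Z$ nor lie in a single sheet. So it meets the image of some $Z_x$, and it has two vertices outside $Z_x$ in different sheets. These two are opposite, and the other two vertices $a,b$ lie in $Z_x$. Then $a,b\in B(x,r+1)$ have a common neighbor outside that ball. By Lemma \ref{square} they are adjacent, a contradiction. Theorem \ref{Cox} now gives (4).
\end{proof}

\section{Groups of small rational dimension}\label{Examples}

Property $(P_d)$ can be obtained from a direct factor, or from the vanishing of an $\ell^2$-Betti number.

\begin{proof}[Proof of Theorem \ref{Thm1}]
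Let $\Lambda=\BZ[1/p]$. We construct finite flag complexes $L_d$ such that $\vcd_kW_{L_d}=d$ for all $\Lambda$-fields $k$, and
$$\vcd W_{L_d}\leq 2d-1,\qquad \tilde H_{2d-2}(L_d;\BF_p)\neq0.$$
By Theorem \ref{Cox} the last condition gives $\vcd_{\BF_p}W_{L_d}\geq 2d-1$. Dimension over a field depends only on the characteristic, so any torsion-free subgroup of finite index in $W_{L_d}$ will then serve as $G$.

Let $L_1$ consist of two points, so that $W_{L_1}$ is the infinite dihedral group $D_\infty$. Given $L_d$, let $L$ be its suspension. Then $W_L=W_{L_d}\times D_\infty$. Thus $\vcd_kW_L=d+1$ for all $\Lambda$-fields $k$, while $\vcd W_L\leq 2d$ and $\tilde H_{2d-1}(L;\BF_p)\neq0$.

Every subgroup of finite index in $W_L$ contains one of the form $\Gamma=\Gamma'\times\BZ$. Let $\chi$ be the projection onto the second factor. Then $\Gamma$ is generated by $\Gamma_m$ and a central element, so it acts trivially on $H_*(\Gamma_m;k)$. Hence $W_L$ has Property $(P_{d+1})$ over $\Lambda$.

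Let $L_{d+1}$ be the complex $L'$ of Proposition \ref{step}. Parts (1) and (2) give $\vcd_kW_{L'}=d+1$ for all $\Lambda$-fields $k$, and $\vcd W_{L'}\leq 2d+1$. Part (3) gives $H_{2d}(L';\BF_p)\neq0$.
\end{proof}

For the hyperbolic example we quote three results. We write $b_j^{(2)}$ for the $j$th $\ell^2$-Betti number.
\begin{itemize}
\item[(a)] Every finite $3$-dimensional simplicial complex has a flag subdivision without full $4$-cycles (Przytycki and \'Swi\c atkowski \cite{PS}).
\item[(b)] If $A$ is a full subcomplex of a flag $2$-sphere, then $b_j^{(2)}(W_A)=0$ for $j\geq2$ (Davis and Okun \cite{DO}).
\item[(c)] Let $H$ be a non-trivial RFRS group of type $F$, with $\cd_\BQ H=d$ and $b_d^{(2)}(H)=0$. Then a subgroup of finite index in $H$ maps onto $\BZ$ with kernel of rational dimension $d-1$ (Fisher \cite[Theorem~E]{Fisher}).
\end{itemize}
All we need to know about the RFRS condition is that finitely generated right-angled Coxeter groups satisfy it virtually \cite{Agol}.

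\begin{prop}\label{L2}
Let $L$ be a finite flag complex with $\vcd_\BQ W_L=d\geq 1$ and $b_d^{(2)}(W_L)=0$. Then $W_L$ has Property $(P_d)$ over $\BQ$.
\end{prop}

\begin{proof}
By (c), every subgroup of finite index contains a torsion-free subgroup $\Gamma$ of finite index with an epimorphism $\chi:\Gamma\to\BZ=\langle t\rangle$ whose kernel $K$ has $\cd_\BQ K<d$. Since $\Gamma$ has type $F$, the $\BQ[t^{\pm1}]$-module $V=H_{d-1}(K;\BQ)$ is finitely generated. The Wang sequence gives $t$-equivariant isomorphisms
$$H_d(\Gamma_m;\BQ)\cong\ker(t^m-1:V\to V).$$
Since $V$ is Noetherian, one of these kernels, say the one for $m_0$, contains all the others. So $t^{m_0}$ acts trivially on all of them. Replace $\Gamma$ by $\Gamma_{m_0}$ and $\chi$ by $\chi/m_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
By (a) there is a flag triangulation $L$, without full $4$-cycles, of a closed connected non-orientable $3$-manifold. The group $W_L$ is hyperbolic. No subcomplex of $L$ has rational homology in degree $3$, and the vertex links are $2$-spheres, so $\vcd_\BQ W_L=3$. Also $H_3(L;\BF_2)\neq0$ and $\vcd W_L=4$.

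We check that $b_3^{(2)}(W_L)=0$ by the inductive argument of \cite{DO}. Let $J$ be a full subcomplex of $L$, let $v$ be a vertex of $J$, and put $A=\Lk_J(v)$. Then $W_J=W_{J-v}*_{W_A}(W_A\times\BZ/2)$. The Mayer--Vietoris sequence gives
$$b_3^{(2)}(W_J)\leq b_3^{(2)}(W_{J-v})+\tfrac12 b_3^{(2)}(W_A)+b_2^{(2)}(W_A).$$
The last two terms vanish by (b), because $A$ is full in the $2$-sphere $\Lk_L(v)$. Induction on the number of vertices of $J$ gives $b_3^{(2)}(W_L)=0$.

By Proposition \ref{L2} we may apply Proposition \ref{step} with $\Lambda=\BQ$, $p=2$, $d=3$ and $n=4$. The resulting group $W_{L'}$ is hyperbolic, with $\vcd_\BQ W_{L'}=3$ and $\vcd W_{L'}\leq 5$. Since $H_4(L';\BF_2)\neq0$, the last inequality is an equality. Let $G$ be a torsion-free subgroup of finite index.
\end{proof}

\section{Divisible classes at infinity}\label{Divisible}

In this section $L$ is an infinite, locally finite, $2$-dimensional flag complex with vertex set $S$. We assume that an infinite cyclic group $\langle t\rangle$ acts freely, simplicially and cocompactly on $L$, and that adjacent vertices lie in different orbits. We also fix an equivariant piecewise linear map $L\to\BR$, where $t$ acts on $\BR$ by translation by $1$.

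Let $K$ be the mapping cylinder of this map. For $s\in S$ let $K_s\subseteq L\subseteq K$ be the closed star of $s$ in the barycentric subdivision of $L$. For $A\subseteq S$ put $K^A=\bigcup_{s\in A}K_s$. With $W=W_L$, form Davis' complex
$$E=(W\times K)/\!\sim,$$
where the equivalence relation is generated by $(w,y)\sim(ws,y)$ for $y\in K_s$. It is a locally finite $3$-dimensional complex on which $W\rtimes\langle t\rangle$ acts properly and cocompactly.

Map $W\rtimes\langle t\rangle$ to the finite group $(\BZ/2)^{S/\langle t\rangle}$ by killing $t$ and sending each vertex to the basis element of its orbit. Every finite subgroup is conjugate into some $W_\sigma$, with $\sigma$ a simplex, and therefore injects. So the kernel, which we denote by $G(L)$, is torsion-free.

\begin{prop}\label{filter}
The group $G=G(L)$ has type $F$, and $\cd G\leq 3$. For every commutative ring $R$:
\begin{enumerate}
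\item $H^*(G;RG)$ is the cohomology of an increasing union of cochain complexes $0=F_0\subseteq F_1\subseteq\cdots$, where $H^*(F_i/F_{i-1})\cong H^*_c(K,L-\sigma_i;R)$ and each $\sigma_i$ is a simplex of $L$ or is empty;
\item $H^*_c(K,L;R)$ is a direct summand of the $R$-module $H^*(G;RG)$.
\end{enumerate}
\end{prop}

\begin{proof}
Enumerate $W$ as $w_1=1,w_2,\dots$, in such a way that $ws$ precedes $w$ whenever $s\in S$ and $\ell(ws)<\ell(w)$. This is possible because each element has only finitely many prefixes. Put $\sigma_i=\{s\in S:\ell(w_is)<\ell(w_i)\}$. For $i>1$ this is a simplex of $L$.

The chambers $wK$ containing a given cell are indexed by a coset of some $W_\tau$. In the enumeration, the shortest element of this coset comes first and the longest comes last. It follows that $w_iK$ meets the earlier chambers in $w_iK^{\sigma_i}$, and meets the later chambers in $w_iK^{S\setminus\sigma_i}$.

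The space $K$ is contractible, and so is $K^{\sigma_i}$ for $i>1$. Hence $E$ is contractible, $E/G$ is a finite $K(G,1)$-complex, and $H^*(G;RG)=H^*_c(E;R)$.

Let $F_i$ consist of the finitely supported cochains which vanish on all chambers after the $i$th. Then $F_i/F_{i-1}\cong C_c^*(K,K^{S\setminus\sigma_i};R)$. There is a proper deformation retraction of $K^{S\setminus\sigma_i}$ onto $L-\sigma_i$. This proves (1).

For a finitely supported cochain $f$ on $E$, the sum $\sum_w(-1)^{\ell(w)}(w^*f)|_K$ is finite and vanishes on every $K_s$. This defines a cochain retraction of $C_c^*(E;R)$ onto $F_1=C_c^*(K,L;R)$, and (2) follows.
\end{proof}

The projection $K\to\BR$ is a proper homotopy equivalence. So the exact sequence of the pair gives
\begin{equation}\label{top}
H^3_c(K,L-\sigma;R)\cong H^2_c(L-\sigma;R).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Take a flag triangulation of the presentation complex of
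$$\langle a,t\mid tat^{-1}=a^p\rangle.$$
Let $L_0$ be the infinite cyclic cover corresponding to $a\mapsto0$, $t\mapsto 1$, with an equivariant map to $\BR$. Every edge of $L_0$ lies in a triangle, and every vertex link is connected.

We compute with the original cell structure. Up to interchanging $t$ and $t^{-1}$, the finitely supported cochains of $L_0$ form the complex
$$\BZ[t^{\pm1}]\xrightarrow{\ u\mapsto(0,(t-1)u)\ }\BZ[t^{\pm1}]^2\xrightarrow{\ (u,v)\mapsto(t-p)u\ }\BZ[t^{\pm1}].$$
Thus $H^0_c(L_0;\BZ)=0$, the map $H^1_c(\BR;\BZ)\to H^1_c(L_0;\BZ)$ is an isomorphism, and
$$H^2_c(L_0;R)\cong\BZ[1/p]\otimes R.$$

We first prove (2), taking $G=G(L_0)$. Since $L_0$ is $2$-dimensional, $H^2_c(L_0-\sigma;\BF_p)$ is a quotient of $H^2_c(L_0;\BF_p)=0$. By \eqref{top} and Proposition \ref{filter}(1), $H^3(G;\BF_pG)=0$. By Proposition \ref{filter}(2), $H^3(G;\BQ G)\neq0$. So $\cd_{\BF_p}G\leq2$ and $\cd_\BQ G=\cd G=3$. A torsion-free group of dimension at most $1$ over a field is free \cite{Dunwoody}, so $\cd_{\BF_p}G=2$.

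For (1), let $L$ be obtained from $L_0$ by doubling every vertex. Thus $L$ has two vertices $v^+,v^-$ for each vertex $v$ of $L_0$, and its simplices are obtained from those of $L_0$ by choosing a sign for each vertex. Map $L$ to $\BR$ through the projection $L\to L_0$. The standing assumptions of this section hold for $L$.

Let $\sigma$ be a simplex of $L$ or the empty set. After renaming, we may assume that all its vertices have sign $-$. Then $L-\sigma$ is obtained from $L_0$ by doubling only the vertices in a certain set $D$. For $v\in D$ replace the generators $v^+,v^-$ of the chain complex by $v^+$ and $v^--v^+$, and extend this change of basis to joins. The difference $v^--v^+$ is a cycle of the augmented complex. So the chain complex splits according to the set $\tau$ of vertices at which a difference occurs. The change of basis mixes only the finitely many simplices over a given simplex of $L_0$, so finitely supported cochains split in the same way. We obtain
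$$H^j_c(L-\sigma;\BZ)\cong H^j_c(L_0;\BZ)\oplus\bigoplus_{\tau}\tilde H^{j-|\tau|}(\Lk_{L_0}\tau;\BZ),$$
where $\tau$ runs over the non-empty simplices of $L_0[D]$.

For $|\tau|=1,2,3$ the link of $\tau$ is, respectively, a connected graph, a non-empty finite set, or empty. So the last sum is free abelian and is concentrated in degree $j=2$. Therefore the restriction $H^j_c(K;\BZ)\to H^j_c(L-\sigma;\BZ)$ is an isomorphism for $j\leq1$. It follows that $H^*_c(K,L-\sigma;\BZ)$ is concentrated in degree $3$. By \eqref{top}, in that degree it is the direct sum of $\BZ[1/p]$ and a free abelian group.

Now let $G=G(L)$. By Proposition \ref{filter}(1), $H^j(G;\BZ G)=0$ for $j\neq3$, and $H^3(G;\BZ G)$ is an increasing union of iterated extensions of torsion-free groups. Hence $G$ is a duality group of dimension $3$. By Proposition \ref{filter}(2), its dualizing module has $\BZ[1/p]$ as a direct summand.
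\end{proof}

\begin{remark}
In the proof of Theorem \ref{Thm1} the rational dimension goes up only when we multiply by $D_\infty$ in order to obtain Property $(P_d)$. We do not know whether this loss can be avoided. In other words, we do not know whether every non-trivial group of type $F$ satisfies
$$\cd G\leq 2\cd_\BQ G-1.$$
This holds when $\cd_\BQ G=1$, by \cite{Dunwoody}. Theorem \ref{Thm1} shows that no smaller bound is possible for any value of $\cd_\BQ G$.
\end{remark}

\end{document}
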